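\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[subsection]{Example}
\newtheorem{rk}[subsection]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Heights of fixed points and real forms]{Heights of fixed points and real forms of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 1$ we construct a smooth complex projective variety which has infinitely many real forms, although its automorphism group is discrete and of type $\mathrm F_n$. In particular the group can be finitely presented. These groups are not of type $\mathrm{FP}_{n+1}$, so the case $n=1$ gives an automorphism group which is finitely generated but not finitely presented.

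The result is sharp: if the group of components of the automorphism group is of type $\mathrm{FP}_\infty$, then there are only finitely many real forms.
\end{abstract}

\maketitle

A real form of a complex projective variety $V$ is a real variety with complexification $V$. Write $\Gamma(V)=\Aut(V)/\Aut^0(V)$. The number of real forms is finite for abelian varieties \cite{BS}, for varieties satisfying the cone conjecture \cite{CF,DGLOWY}, and whenever $\Gamma(V)$ is virtually solvable \cite{DGLOWY}. Lesieutre \cite{Le} found the first variety with infinitely many real forms. His construction also showed that $\Gamma(V)$ need not be finitely generated, answering a question of Mazur \cite{Ma}. Both phenomena are now known to occur for surfaces \cite{DO}, for rational varieties \cite{DOY1}, and for rational surfaces \cite{DOY2,DOYZ}. As far as we know, whenever finite generation of $\Gamma(V)$ has been decided for a variety with infinitely many real forms, it has failed. This pattern led Dinh, Gachet, Lin, Oguiso, Wang and Yu to ask whether, and in what sense, infinitely many real forms force the automorphism group to be large \cite[Question~1.1]{DGLOWY}. They proved that $\Gamma(V)$ must contain a non-abelian free group. Their results do not decide whether it can be finitely generated.

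We settle this question in terms of finiteness properties. For every $n$ there is a variety with infinitely many real forms whose automorphism group is of type $\mathrm F_n$ (Theorem~\ref{main}), and there is none for which $\Gamma(V)$ is of type $\mathrm{FP}_\infty$ (Theorem~\ref{sharp}). Recall that type $\mathrm F_1$ means finitely generated and type $\mathrm F_2$ means finitely presented. Our varieties also appear to be the first for which $\Gamma(V)$ is finitely generated but not finitely presented, or of type $\mathrm F_n$ but not $\mathrm F_{n+1}$.

The real forms are distinguished by an argument from geometric group theory. Brady, Clay and Dani \cite{BCD}, following Feighn--Mess \cite{FM} and Leary--Nucinkis \cite{LN}, separate conjugacy classes of finite-order elements in the kernel of a height function by the heights of their unique fixed points. We arrange for such a kernel to be the full automorphism group of a variety, with complex conjugation as the element of finite order. The height is read from derivatives at a fixed point on a product of K3 surfaces. Cutting an automorphism group down to a stabilizer by blowing up is the method of \cite{Le,DO,DOY1}. The new ingredients are a surface on which the stabilizer and its derivative can be computed exactly, and a blow-up which ties together the derivatives on the different factors.

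\section{Counting real forms by heights}\label{sec:heights}

A \emph{real structure} on a complex projective variety $X$ is an antiholomorphic involution. Isomorphism classes of real forms correspond to real structures up to conjugation by $\Aut(X)$; see \cite[III.1]{Se}. If $c$ is one real structure, then the real structures are exactly the involutions in the coset $\Aut(X)c$.

Proposition~\ref{count} adapts \cite[Proposition~1.1]{BCD} to this setting. We allow heights in any abelian group, and we obtain an exact count. For non-positively curved complexes we refer to \cite{BH}.

\medskip
\noindent\textbf{Model Situation.}
Let $B$ be a compact, connected, non-positively curved cell complex, with an isometric involution $\sigma$ whose only fixed point is a vertex $b_0$. Then $\sigma$ acts on $G=\pi_1(B,b_0)$. Let $A$ be an abelian group on which $\sigma$ also acts, let
\[
\varphi\colon G\to A
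\]
be an equivariant epimorphism, and put $K=\ker\varphi$. Finally, let $X$ be a complex projective variety with a real structure $c$. Assume that $\Aut(X)$ is identified with $K$ in such a way that conjugation by $c$ becomes $\sigma$.

\begin{prop}\label{count}
In the model situation, the isomorphism classes of real forms of $X$ are in bijection with the fixed subgroup $A^\sigma$.
\end{prop}

\begin{proof}
We must count the $K$-conjugacy classes of involutions in the coset $K\sigma$ of $G\rtimes\langle\sigma\rangle$. This group acts on the CAT(0) space $\widetilde B$, with $\sigma$ fixing a lift $x_0$ of $b_0$. The coset $G\sigma$ consists of all lifts of the involution of $B$.

An involution $\tau\in G\sigma$ fixes the midpoint of $[x_0,\tau x_0]$. Its fixed set is convex and lies in the discrete set $Gx_0$, so it is a single vertex. Conversely, $gx_0$ is fixed by exactly one element of $G\sigma$, namely $g\sigma g^{-1}$. Thus taking fixed points is a $G$-equivariant bijection from the involutions in $G\sigma$ to $Gx_0$.

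Call $\varphi(g)$ the \emph{height} of $gx_0$. Two vertices of $Gx_0$ lie in the same $K$-orbit exactly when they have the same height, and every height occurs. Since $g\sigma g^{-1}=g\,\sigma(g)^{-1}\cdot\sigma$, this involution lies in $K\sigma$ exactly when $\varphi(g)\in A^\sigma$.
\end{proof}

The groups that we shall realize are variants of those in \cite[Example~1.2]{BCD}.

\begin{ex}\label{kernel}
Let $m\geq2$, let $\Phi$ be the free group on $a$ and $b$, and write $[g]\in\Z^2$ for the image of $g\in\Phi$ in the abelianization. Take $B$ to be the product of $m$ roses with two petals each, so that $G=\Phi^m$. Let $\sigma$ exchange the two oriented petals of every rose. It fixes only the vertex of $B$. Define
\[
\varphi\colon\Phi^m\to\Z^2,\qquad
\varphi(g_1,\dots,g_m)=[g_1]+2[g_2]+\dots+m[g_m],
\]
and let $K_m$ be the kernel. (The weights will be used to prevent automorphisms from permuting the factors.) The map $\varphi$ is onto, and it is equivariant when $\sigma$ exchanges the coordinates of $\Z^2$. Here $A^\sigma\cong\Z$.

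The finiteness properties of $K_m$ are given by a theorem of Meinert \cite{Me}; compare \cite{BB}. It concerns a subgroup $N$, containing the commutator subgroup, of a finite direct product of finitely generated non-abelian free groups. Such a subgroup is of type $\mathrm F_k$ if and only if it is of type $\mathrm{FP}_k$, if and only if every non-zero homomorphism from the product to $\R$ which kills $N$ is non-zero on more than $k$ factors. Each factor of $\Phi^m$ has finite-index image in $\Z^2$, so for $N=K_m$ every such homomorphism is non-zero on all $m$ factors. Hence $K_m$ is of type $\mathrm F_{m-1}$ and not of type $\mathrm{FP}_m$.
\end{ex}

\section{Automorphism groups of type $\mathrm F_n$}\label{sec:construction}

In this section we realize Example~\ref{kernel} on a projective variety. The same construction, with other values of the parameters, shows that the abstract automorphism group does not determine whether the number of real forms is finite.

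\begin{theorem}\label{main}
For every $n\geq1$ there are smooth, simply connected, complex projective varieties $X$ and $X'$ of dimension $2n+2$ with the following properties.
\begin{enumerate}
\item The groups $\Aut(X)$ and $\Aut(X')$ are discrete and isomorphic to $K_{n+1}$. In particular they are of type $\mathrm F_n$ but not of type $\mathrm{FP}_{n+1}$.
\item The variety $X$ has infinitely many real forms.
\item The variety $X'$ has exactly one real form.
\end{enumerate}
\end{theorem}

Thus finitely generated examples occur in dimension $4$, and finitely presented ones in dimension $6$.

\medskip
\noindent\textbf{A family of K3 surfaces.}
Smooth surfaces of tridegree $(2,2,2)$ in $(\PP^1)^3$ carry a well-known action of $\Z/2*\Z/2*\Z/2$; see \cite{We,CO}. We use singular ones, so that the action has a fixed point. General facts about K3 surfaces can be found in \cite{Hu}.

Let $x,y,z$ be affine coordinates on $(\PP^1)^3$ and let $o$ be the origin. Put
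\[
\xi=x+y+z,\qquad \eta=\alpha x+\beta y+z,\qquad
F=\xi\eta+\sum t_{ijk}\,x^iy^jz^k ,
\]
where the sum is over the $17$ triples with $0\leq i,j,k\leq 2$ and $i+j+k\geq3$. We regard $F$ as a point of the space $\C^{19}$ of parameters $(\alpha,\beta,t_{ijk})$. It defines a divisor $\overline S\subset(\PP^1)^3$ of tridegree $(2,2,2)$.

\begin{lemma}\label{open}
For $F$ in a non-empty Zariski open set $\mathcal U\subset\C^{19}$:
\begin{enumerate}
\item $\alpha\beta(\alpha-\beta)\neq0$, and the cubic part of $F$ is not identically zero on the line $\xi=\eta=0$;
\item $\overline S$ is smooth away from $o$;
\item $\overline S$ contains no fibre of the three projections $(\PP^1)^3\to(\PP^1)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions are constructible, so we may fix general $\alpha,\beta$ and check them for general $t_{ijk}$. The line in (1) is spanned by $(\beta-1,1-\alpha,\alpha-\beta)$, where the monomial $xyz$ is non-zero. This gives (1).

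At a point with at least two non-zero coordinates, counting $\infty$ as non-zero, one of the sections $x^2y^2$, $x^2z^2$, $y^2z^2$, $x^2y^2z^2$ of $\mathcal O(2,2,2)$ does not vanish. On the coordinate axes $\xi\eta$ restricts to $\alpha x^2$, $\beta y^2$ and $z^2$. So the linear system spanned by $\xi\eta$ and the $17$ monomials has $o$ as its only base point, and (2) is Bertini's theorem.

For (3), write $F=F_2x^2+F_1x+F_0$. We need the forms $F_0,F_1,F_2$ of bidegree $(2,2)$ to have no common zero in $(\PP^1)^2$. There is none with $y=0$ or $z=0$, since $F_0(y,0)=\beta y^2$, $F_0(0,z)=z^2$ and $F_2(0,0)=\alpha$. At any other point their vanishing imposes three independent conditions, on $t_{022}$, $t_{122}$ and $t_{222}$. These points form a surface, so for general $t_{ijk}$ none of them is a common zero. The other two projections are treated in the same way.
\end{proof}

Let $F\in\mathcal U$, and let $S=S_F$ be the strict transform of $\overline S$ in the blow-up of $(\PP^1)^3$ at $o$. Its exceptional curve consists of two lines $C_1=\{\eta=0\}$ and $C_2=\{\xi=0\}$, which meet at a point $p$. Since $\alpha\neq\beta$, the functions
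\[
u=\eta/z,\qquad v=\xi/z,\qquad z
\]
are coordinates on the blow-up, centred at $p$. In them $S$ has an equation $uv+zU(u,v,z)=0$, where $U(0)\neq0$ by Lemma~\ref{open}(1). So $S$ is smooth at $p$. It is smooth at the other points of the Cartier divisor $C_1+C_2$, because that divisor is smooth there. Thus $o$ is a singularity of type $A_2$, and its minimal resolution $S$ is a K3 surface. Note that $u,v$ are local coordinates on $S$ at $p$, and that $z$ lies in the square of the maximal ideal $\mm_p$ of $S$ at $p$.

By Lemma~\ref{open}(3), forgetting $x$, $y$ or $z$ makes the normal surface $\overline S$ a finite double cover of $(\PP^1)^2$. Let $s_1,s_2,s_3$ be the three covering involutions. They fix the singular point $o$, so they lift to $S$, where they preserve $C_1\cup C_2$ and fix $p$. Put $W=\langle s_1,s_2,s_3\rangle$ and $(\alpha_1,\alpha_2,\alpha_3)=(\alpha,\beta,1)$.

\begin{lemma}\label{derivative}
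We have $s_i^*u\equiv-\alpha_i v$ and $s_i^*v\equiv-\alpha_i^{-1}u$ modulo $\mm_p^2$. In particular each $s_i$ exchanges $C_1$ and $C_2$.
\end{lemma}

\begin{proof}
Let $\mm_o$ be the maximal ideal of $\overline S$ at $o$. In the notation of the last proof, $s_1^*x=-x-F_1/F_2$, and the linear part of $F_1$ is $(\alpha+\beta)y+(\alpha+1)z$. Hence $s_1^*x\equiv x-\xi-\eta/\alpha$ modulo $\mm_o^2$. Likewise $s_2^*y\equiv y-\xi-\eta/\beta$ and $s_3^*z\equiv z-\xi-\eta$. It follows that
\[
s_i^*\eta\equiv-\alpha_i\xi,\qquad s_i^*\xi\equiv-\alpha_i^{-1}\eta\pmod{\mm_o^2},
\]
and that $s_i^*z-z\in(\xi,\eta)+\mm_o^2$. Near $p$ the ideal $\mm_o$ pulls back to $(z)$, and $z\in\mm_p^2$. So $s_i^*z\in z(1+\mm_p)$, and dividing the displayed congruences by $s_i^*z$ gives the result.
\end{proof}

Let $h_1,h_2,h_3\in\NS(S)$ be the fibre classes of the maps $x,y,z\colon S\to\PP^1$. Then $h_i^2=0$, $h_i\cdot h_j=2$ for $i\neq j$, and $h_i\cdot C_k=0$. The three maps have connected fibres, so $h^0(S,h_i)=2$. By Riemann--Roch it follows that $h_i$ is primitive in $\NS(S)$.

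The classes $h_1,h_2,h_3,C_1,C_2$ span a lattice $N$ of rank $5$. Call $F\in\mathcal U$ \emph{generic} if $S_F$ has Picard number $5$ and $\alpha,\beta$ are multiplicatively independent.

\begin{lemma}\label{generic}
There is a generic $F$ with $\beta=\overline\alpha$ and $t_{jik}=\overline{t_{ijk}}$ for all $i,j,k$. There is also a generic $F$ all of whose parameters are real.
\end{lemma}

\begin{proof}
We first show that, for a fixed surface $S$, the set of $F\in\mathcal U$ with $S_F\cong S$ is contained in countably many constructible sets of dimension at most $4$. There are countably many possibilities for the triple $(h_1,h_2,h_3)$ in $\NS(S)$, and the triple determines the map $S\to(\PP^1)^3$ up to $\PGL_2^3$. Two polynomials giving the same triple therefore differ by an element of the $6$-dimensional stabilizer of $o$ in $\PGL_2^3$. Both of their quadratic parts are divisible by $x+y+z$. This leaves at most two possibilities, up to a scalar, for the diagonal derivative of that element at $o$. Hence the element lies in a set of dimension $4$.

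The surfaces $S_F$ form a smooth family over $\mathcal U$. Mark this family over a ball $\mathcal B\subset\mathcal U$. Suppose that an integral class outside $N\otimes\Q$ is of type $(1,1)$ throughout $\mathcal B$. Then the period map sends the $19$-dimensional ball into a period domain of dimension $20-6=14$, so its fibres have dimension at least $5$. The surfaces in a fibre are isomorphic by the Torelli theorem, contrary to the first paragraph.

Consequently the non-generic points of $\mathcal B$ lie in countably many proper analytic subsets. Each of the two sets of conditions in the lemma defines a real form of the vector space $\C^{19}$. Such a real subspace meets $\mathcal U$, and we may centre $\mathcal B$ on it. It meets each proper analytic subset of $\mathcal B$ in a set of measure zero, so it contains generic points.
\end{proof}

\medskip
\noindent\textbf{The stabilizer of the two curves.}
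From now on $F$ is generic.

\begin{lemma}\label{stabilizer}
The group $W$ is the free product of the groups $\langle s_i\rangle$, and it is the full stabilizer of $C_1\cup C_2$ in $\Aut(S)$.
\end{lemma}

\begin{proof}
Let $L=\Z h_1+\Z h_2+\Z h_3$ and $h=h_1+h_2+h_3$. For $e=\sum n_ih_i$ we have
\[
e^2=4(n_1n_2+n_1n_3+n_2n_3),\qquad e\cdot h=4(n_1+n_2+n_3).
\]
The involution $s_1$ fixes $h_2$ and $h_3$. A general curve $x=\text{const}$ on $\overline S$ projects isomorphically to a curve of bidegree $(2,2)$, whose preimage is the original curve together with its image under $s_1$. Hence $s_1^*h_1=-h_1+2h_2+2h_3$. Similar formulas hold for $s_2$ and $s_3$. So the $s_i$ act on the hyperbolic plane of $L\otimes\R$ as the reflections in the sides of the ideal triangle with vertices $h_1,h_2,h_3$. This proves the first assertion.

Let $e\in L$ be a non-zero class in the closed positive cone, so that $e\cdot h$ is a positive multiple of $4$. If $n_i<0$, then applying $s_i^*$ changes $n_1+n_2+n_3$ by $2n_i$ and so lowers $e\cdot h$. Repeating this, we can move $e$ by $W$ until all $n_i\geq0$. If $e^2=0$, the result is a multiple of some $h_j$.

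Now let $g\in\Aut(S)$ preserve $C_1\cup C_2$. As the Picard number is $5$, the space $L\otimes\Q$ is the orthogonal complement of $C_1$ and $C_2$, and $g^*$ preserves it. The class $g^*h_i$ is isotropic, nef, and primitive in $\NS(S)$. By the last paragraph it is therefore $W$-equivalent to some $h_j$. In particular $g^*L\subset L$, and then $g^*L=L$.

After composing $g$ with an element of $W$, we may assume that $g^*h=\sum n_ih_i$ with all $n_i\geq0$. Since $h^2=12$, the triple $(n_i)$ is $(1,1,1)$ or a permutation of $(3,1,0)$. In the second case $g^*h\cdot h_j=2$ for some $j$, which is impossible because $h\cdot L\subset4\Z$. So $g^*h=h$. Now $g^*h_i\cdot h=4$ cannot be lowered, so $g^*h_i$ has non-negative coefficients and equals some $h_j$. Hence $g$ is induced by an automorphism $\gamma$ of $(\PP^1)^3$ which preserves $\overline S$ and fixes $o$. It remains to show that $g=1$.

The derivative of $\gamma$ at $o$ permutes the coordinate axes, by a permutation $\pi$ say, and preserves the cone $\xi\eta=0$. The function $\eta/\xi$ takes the value $\alpha_i$ on the $i$th axis. So there are a constant $\kappa$ and a sign $\epsilon$ with
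\[
\alpha_{\pi(i)}=\kappa\,\alpha_i^{\epsilon}\qquad(i=1,2,3),
\]
where $\epsilon=1$ exactly when each of the planes $\xi=0$ and $\eta=0$ is preserved. The elements $\alpha,\beta,1$ are the vertices of a non-degenerate triangle in $\langle\alpha,\beta\rangle\cong\Z^2$. No point reflection and no non-trivial translation preserves such a triangle. Thus $\epsilon=1$ and $\pi$ is trivial.

The derivative of $\gamma$ is now diagonal and preserves the plane $\xi=0$, so it is a scalar. As in Lemma~\ref{derivative}, this gives $g^*u\equiv u$ and $g^*v\equiv v$ modulo $\mm_p^2$. Moreover $g$ acts trivially on $\NS(S)$, so it has finite order. An automorphism of finite order with trivial derivative at a fixed point is the identity.
\end{proof}

The subgroup of words of even length in $W$ is free on $a=s_1s_3$ and $b=s_2s_3$. We identify it with the group $\Phi$ of Example~\ref{kernel}. By Lemmas~\ref{derivative} and~\ref{stabilizer} it is the group of all automorphisms of $S$ which preserve both $C_1$ and $C_2$. Define $\chi\colon\Phi\to\C^*$ by $\chi(a)=\alpha$ and $\chi(b)=\beta$. Lemma~\ref{derivative} gives, for $g\in\Phi$ and modulo $\mm_p^2$,
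\begin{equation}\label{tangent}
\begin{aligned}
g^*u&\equiv\chi(g)\,u, & g^*v&\equiv\chi(g)^{-1}v,\\
(gs_3)^*u&\equiv-\chi(g)\,v,\qquad & (gs_3)^*v&\equiv-\chi(g)^{-1}u.
\end{aligned}
\end{equation}
Since $F$ is generic, $\chi$ induces an embedding of $\Z^2$ in $\C^*$.

\medskip
\noindent\textbf{Cutting out the kernel.}
Let $m=n+1\geq2$. We need the following standard fact.

\begin{lemma}\label{product}
Every birational self-map $g$ of $S^m$ has the form
\[
g(y_1,\dots,y_m)=(g_1y_{\pi(1)},\dots,g_my_{\pi(m)})
\]
for a permutation $\pi$ and automorphisms $g_i$ of $S$.
\end{lemma}

\begin{proof}
The holomorphic $2$-forms on $S^m$ have a basis $\omega_1,\dots,\omega_m$, where $\omega_i$ is pulled back from the $i$th factor. Those with vanishing exterior square are the multiples of a single $\omega_i$. So there is a permutation $\pi$ such that $g^*\omega_i$ is a non-zero multiple of $\omega_{\pi(i)}$. The kernel of $\omega_i$ is the tangent space to the fibres of $\pr_i$. Hence $\pr_i\circ g=g_i\circ\pr_{\pi(i)}$ for a rational self-map $g_i$ of $S$. Each $g_i$ is birational, and birational self-maps of a K3 surface are automorphisms.
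\end{proof}

In $Y_0=S^m$, the subvarieties $D_1=C_1^m$ and $D_2=C_2^m$ have codimension $m$ and meet only at $P=(p,\dots,p)$. Let $Y_1\to Y_0$ be the blow-up of $P$. Its exceptional divisor $E\cong\PP^{2m-1}$ has homogeneous coordinates $u_1,v_1,\dots,u_m,v_m$. Choose a real number $\lambda\neq0$ with $\lambda^2\notin\langle\alpha,\beta\rangle$, and let $Z\subset E$ be the hypersurface
\begin{equation}\label{hypersurface}
u_1u_2^2\cdots u_m^m=\lambda\,v_1v_2^2\cdots v_m^m .
\end{equation}
It is reduced and irreducible, since the equation is linear in $u_1$ with coprime coefficients. Let $R\subset Y_1$ be the reduced union of $Z$ with the strict transforms of $D_1$ and $D_2$. These strict transforms meet $E$ in dimension $m-1<\dim Z$. So $R$ has three irreducible components, all of codimension at least $2$, and $Z$ is the only one contained in $E$.

Let $X_F\to Y_1$ be the functorial principalization of the ideal of $R$ \cite[Theorem~3.35]{Ko}. It is a sequence of blow-ups with smooth centres, it is an isomorphism over $Y_1\setminus R$, and it makes the ideal of $R$ invertible. Its formation commutes with isomorphisms and with change of ground field. Hence every holomorphic or antiholomorphic automorphism of $Y_1$ preserving $R$ lifts to $X_F$. The variety $X_F$ is smooth and projective of dimension $2m$. It is simply connected because it is birational to $S^m$.

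\begin{prop}\label{aut}
As groups of birational maps of $S^m$, we have $\Aut(X_F)=K_m$.
\end{prop}

\begin{proof}
The ideal of $R$ is not invertible at any point of $R$. So $R$ is exactly the set over which $X_F\to Y_1$ fails to be an isomorphism, and $D_1\cup D_2$ is the corresponding set for $X_F\to Y_0$.

Let $g\in\Aut(X_F)$. By Lemma~\ref{product}, $g$ descends to an automorphism of $Y_0$, given by a permutation $\pi$ and automorphisms $g_i$ of $S$. It preserves $D_1\cup D_2$, so it fixes $P$ and lifts to $Y_1$. There it preserves $E$ and $R$, and hence $Z$. Conversely, an automorphism of $Y_0$ which preserves $D_1\cup D_2$ and $Z$ lifts to $X_F$. We determine these automorphisms.

Suppose first that $g$ preserves each $D_j$. This means that every $g_i$ lies in $\Phi$. Put $\theta=\prod_i\chi(g_i)^i$. By \eqref{tangent}, $g$ pulls \eqref{hypersurface} back to
\[
\theta\prod_i u_{\pi(i)}^{\,i}=\lambda\theta^{-1}\prod_i v_{\pi(i)}^{\,i}.
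\]
This defines $Z$ exactly when $\pi$ is trivial and $\theta^2=1$. Since $\chi$ embeds $\Z^2$ in $\C^*$, the last condition says that $\varphi(g_1,\dots,g_m)=0$.

Suppose instead that $g$ exchanges $D_1$ and $D_2$. By Lemma~\ref{stabilizer} we have $g_i=g_i's_3$ with $g'_i\in\Phi$ for every $i$. Put $\theta=\prod_i\chi(g_i')^i$. This time \eqref{hypersurface} pulls back to
\[
\theta\prod_i v_{\pi(i)}^{\,i}=\lambda\theta^{-1}\prod_i u_{\pi(i)}^{\,i}.
\]
For this to define $Z$ we would need $\theta^2=\lambda^2$, which the choice of $\lambda$ excludes.
\end{proof}

In particular $\Aut(X_F)$ is countable, and hence discrete.

\medskip
\noindent\textbf{The real forms.}
We can now prove Theorem~\ref{main}. By Lemma~\ref{generic}, choose a generic $F$ with $\beta=\overline\alpha$ and $t_{jik}=\overline{t_{ijk}}$, and put $X=X_F$. The antiholomorphic involution
\[
c(x,y,z)=(\overline y,\overline x,\overline z)
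\]
carries each of the functions $F,\xi,\eta,z$ to its complex conjugate. So it lifts to $S$, preserves $C_1$ and $C_2$, and conjugates the coordinates $u$ and $v$. Let it act diagonally on $S^m$. Since $\lambda$ is real, it preserves $R$ and lifts to a real structure on $X$.

As $c$ exchanges the first two factors of $(\PP^1)^3$, we have $cs_1c=s_2$ and $cs_3c=s_3$. Thus conjugation by $c$ exchanges $a$ and $b$ in each factor of $\Phi^m$. By Proposition~\ref{aut} we are in the model situation, with the data of Example~\ref{kernel}. Proposition~\ref{count} shows that the real forms of $X$ are in bijection with $\Z$. Explicitly, they are given by the real structures $w^jcw^{-j}$ for $j\in\Z$, where $w=(ab,1,\dots,1)$.

Next choose a generic $F'$ with real parameters, and put $X'=X_{F'}$. Ordinary complex conjugation lifts to a real structure $c'$ on $X'$. It commutes with each $s_i$, and hence with $\Aut(X')=K_m$. If $kc'$ is an involution with $k\in K_m$, then $k^2=1$, and so $k=1$ because $K_m$ is torsion-free. Hence $X'$ has exactly one real form. The finiteness properties of $K_m$ were recorded in Example~\ref{kernel}. \qed

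\begin{rk}
Our construction needs at least two K3 factors. We do not know whether a projective surface with finitely generated automorphism group can have infinitely many real forms.
\end{rk}

\section{Automorphism groups of type $\mathrm{FP}_\infty$}\label{sec:sharp}

Here we show that Theorem~\ref{main} cannot be extended to $n=\infty$. This is a short consequence of a theorem of Brown: a group with a finite-index subgroup of type FP has only finitely many conjugacy classes of subgroups of any given prime power order \cite[IX.13.2]{Br}.

\begin{theorem}\label{sharp}
Let $V$ be a complex projective variety. If $\Gamma(V)$ is of type $\mathrm{FP}_\infty$, then $V$ has only finitely many real forms.
\end{theorem}

\begin{proof}
We may assume that $V$ has a real structure $c$. Put $\Gamma=\Gamma(V)$ and $\widehat\Gamma=\Gamma\rtimes\langle c\rangle$. By \cite[Theorem~1.2]{DGLOWY}, it is enough to show that $H^1(\langle c\rangle,\Gamma)$ is finite. This is the set of $\Gamma$-conjugacy classes of involutions in the coset $\Gamma c$.

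The group $\widehat\Gamma$ acts on $\NS(V)$ modulo torsion, and the kernel of this action is finite \cite[Theorem~2.10]{Bri}. Let $\Lambda\leq\GL_r(\Z)$ be the image. Type $\mathrm{FP}_\infty$ passes to finite extensions, to finite-index subgroups, and to quotients by finite normal subgroups. Also $\GL_r(\Z)$ has finite virtual cohomological dimension. Hence a torsion-free subgroup of finite index in $\Lambda$ is of type FP.

By Brown's theorem, $\Lambda$ has finitely many conjugacy classes of subgroups of order at most $2$. Each such subgroup has finite preimage in $\widehat\Gamma$, so $\widehat\Gamma$ has finitely many conjugacy classes of involutions. Each of these is a union of at most two $\Gamma$-conjugacy classes.
\end{proof}

\end{document}
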